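\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\V}{\mathbf V}
\newcommand{\tG}{\widetilde G}
\newcommand{\wot}{\,\widehat\otimes\,}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\title[Trilinear forms]{Trilinear forms in natural characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq 5$, $G=\PGL_2(\Q_p)$, and let $\tau$ be a tensor product of three mod $p$ representations of $\GL_2(\Q_p)$ of finite length whose central characters multiply to $1$. We compute the Euler characteristic of $\Ext^*_G(\tau,1)$, and show that Galois cohomology decides when these groups are concentrated in degree $3$. For three supersingular representations they always are, and the multiplicity is $8$. If no two of the three are twists of each other, then $\tau$ is stably isomorphic to eight copies of the regular representation of $G$. These results lift to Banach representations, and they yield a triple product $p$-adic $L$-function with no condition on slopes.
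\end{abstract}

\maketitle

\section{Introduction}

The theory of invariant trilinear forms for $\GL_2$ over a $p$-adic field begins with Prasad \cite{P1}. These forms are the local factors of the periods that compute central values of triple product $L$-functions \cite{HK}, \cite{Ic}, and they are the case $\SO_4\times\SO_3$ of the Gan-Gross-Prasad restriction problem. Prasad \cite{P2} later asked for all the Ext groups in such problems. Chan and Savin \cite{CS} obtained Ext-vanishing from a structure theorem: the Iwahori component of the Steinberg representation of $\SO_{2n+2}$, restricted to $\SO_{2n+1}$, is an explicit projective module. For $n=1$ this is a statement about a tensor product.

All of this concerns complex representations. For the mod $p$ and $p$-adic representations of the $p$-adic Langlands correspondence the picture is different. Fan \cite{Fa} and Liu, Wang and Yang \cite{LWY} proved that in characteristic $p$ there are no invariant multilinear forms, as soon as one factor is irreducible and infinite dimensional. For restriction to a torus, Chen and Wang \cite{CW}, following Morra \cite{Mo}, found that the multiplicity moves to a higher Ext group. In this paper we find the missing trilinear forms, and the structure theorem behind them.

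\smallskip

Let $p\geq 5$, $\tG=\GL_2(\Q_p)$ and $G=\PGL_2(\Q_p)$. Let $k$ be a sufficiently large finite field of characteristic $p$. Let $\pi_1,\pi_2,\pi_3$ be smooth representations of $\tG$ over $k$, of finite length, whose central characters multiply to $1$. Then
\[
\tau=\pi_1\otimes\pi_2\otimes\pi_3
\]
is a representation of $G$. Let $d(\pi)$ be the dimension of the Galois representation $\V(\pi)$ defined by Colmez \cite{Co}. It is additive, and equals $0$ for a character, $1$ for a principal series and $2$ for a supersingular representation. The first result (Theorem \ref{T:ep}) is that the groups $\Ext^i_G(\tau,k)$ are finite dimensional and
\[
\sum_i(-1)^i\dim\Ext^i_G(\tau,k)=-d(\pi_1)\,d(\pi_2)\,d(\pi_3).
\]

The second result (Theorem \ref{T:blocks}) determines when only one group survives. Blocks of representations of $\tG$ correspond to two-dimensional semisimple Galois representations \cite{Pa2}. Fix three blocks, with Galois representations $\bar\rho_1,\bar\rho_2,\bar\rho_3$, and put $\bar V=\bar\rho_1\otimes\bar\rho_2\otimes\bar\rho_3\otimes\omega^{-1}$, where $\omega$ is the mod $p$ cyclotomic character. Then
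\[
\Ext^i_G(\tau,k)=0\ \text{ for all $i\neq 3$ and all $\pi_j$ in these blocks}
\iff H^0(\Q_p,\bar V)=0 .
\]
The condition always holds for three supersingular representations, and then $\Ext^3_G(\tau,k)$ has dimension $8$.

The third result (Theorem \ref{T:free}) identifies $\tau$ itself. If the $\pi_j$ are supersingular, and no two of them are twists of each other over $\bar k$, then for some $m$
\[
\tau\oplus C_c^\infty(G)^{m}\cong C_c^\infty(G)^{m+8}.
\]
So, stably, the tensor product does not depend on the three representations. This is the counterpart in characteristic $p$ of the projectivity theorem of \cite{CS}.

\smallskip

These results have consequences in characteristic $0$. They lift to unitary Banach representations (Corollary \ref{C:banach}). Over the universal deformation ring of three irreducible $\bar\rho_j$, the groups $\Ext^3$ form a free module of rank $8$. The periods of $p$-adic automorphic forms on a definite quaternion algebra define a section of this module, twisted by the modules of eigenforms (Theorem \ref{T:L}). It is a triple product $p$-adic $L$-function with eight components. The constructions of \cite{Hs} and \cite{GS} require ordinary or finite slope families, and the framework of \cite{Lo} requires a Panchishkin condition; nothing of this kind is assumed here.

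\smallskip

The main step is to cut the cube of the Bruhat-Tits tree according to the median of three points. The coefficient systems that we use come from \cite{BP} and \cite{Co}, the uniserial structure of their halves from \cite{Pa1}, and the duality for a single representation from \cite{Ko} and \cite{SS}. If two of the factors are principal series, the second result is close to the split torus case of \cite{CW}.

The results have limits. We treat only $\Q_p$ and $p\geq5$, and no larger Gan-Gross-Prasad pair. We do not know whether one can take $m=0$. For Banach representations with $H^0(\Q_p,\bar V)\neq0$ we obtain only finiteness and the Euler characteristic.

\section{Basic case}

Until Section \ref{S:families} all representations are smooth and defined over $k$, and $k$ is large enough for the irreducible representations that occur to be absolutely irreducible. Representations of $\tG$ have a central character, which is kept fixed when computing Ext. We write $Y^\vee$ for the full dual and $\ind$ for compact induction. Let $\T$ be the tree of $G$. Let $K$ be the stabilizer of a vertex, $I\subset K$ the stabilizer of an oriented edge, $\tilde I$ the stabilizer of the unoriented edge, and $\epsilon$ the non-trivial character of $\tilde I/I$.

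Let $S\subset G$ be a compact open subgroup. Since $p\geq5$, it has no element of order $p$, and we have the following facts from \cite{La} and \cite{Se}. The algebra $k[[S]]$ is noetherian of global dimension $3$. Hence an admissible representation has a resolution of length at most $3$ by admissible injective ones, that is, by direct summands of $C^\infty(S)^n$. The functor $H^i(S,-)=\Ext^i_{k[[S]]}(k,-)$ is defined on all $k[[S]]$-modules and commutes with direct limits. On smooth representations it is the usual cohomology. As the adjoint action has determinant $1$, Poincar\'e duality takes the form
\begin{equation}\label{E:pd}
H^i(S,Y^\vee)=\Ext^i_S(Y,k)\cong H^{3-i}(S,Y)^\vee
\end{equation}
for smooth $Y$, and it exchanges restriction and corestriction.

The class $[Y]$ of an admissible representation in the Grothendieck group is a unique combination of injective envelopes of irreducible representations. It is determined by the Euler characteristics $\chi(S,A\otimes Y)$, for $A$ finite dimensional.

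\begin{lemma}\label{L:finite}
Every finite dimensional representation of $K$ or $\tilde I$ has class $0$.
\end{lemma}
\begin{proof}
An irreducible representation $A$ factors through $\PGL_2(\F_p)$, or through a dihedral group of order $2(p-1)$, so it is self-dual. By \eqref{E:pd}, $\chi(S,A)=-\chi(S,A)$. Hence $\chi$ vanishes on all finite dimensional representations.
\end{proof}

Tensoring the exact sequence $0\to\ind_{\tilde I}^G\epsilon\to\ind_K^Gk\to k\to0$ with a representation $\tau$ of $G$ gives
\begin{equation}\label{E:mv}
\cdots\to\Ext^i_G(\tau,X)\to\Ext^i_K(\tau,X)\to\Ext^i_{\tilde I}(\tau\otimes\epsilon,X)\to\Ext^{i+1}_G(\tau,X)\to\cdots
\end{equation}
For $X=k$ the middle map is dual to corestriction from $I$ to $K$. Let $\bar e$ denote the reverse of an oriented edge $e$. A function $c$ on oriented edges is \emph{alternating} if $c(\bar e)=-c(e)$. It is \emph{closed} at a vertex $v$ if its values on the edges with tail $v$ add up to $0$. By \eqref{E:pd} and \eqref{E:mv}, $\Ext^i_G(\tau,k)=0$ for $i>4$, and $\Ext^4_G(\tau,k)$ is dual to the space of $G$-equivariant, alternating, everywhere closed functions with values in $\tau$.

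\smallskip

The basic case is the regular representation $\CC=C_c^\infty(G)=\ind_K^GC^\infty(K)$. By \eqref{E:pd}, $\Ext^i_G(\CC,k)$ is $k$ for $i=3$ and $0$ otherwise. Call a representation of $G$ \emph{locally injective} if it is injective over every compact open subgroup. Let $\mathcal P$ be the category of direct summands of the representations $\CC^n$. Its objects are locally injective. By Frobenius reciprocity,
\begin{equation}\label{E:proj}
\Ext^i_G(P,X)=0\quad\text{if $i>0$, $P\in\mathcal P$ and $X$ is locally injective.}
\end{equation}

We also record what \eqref{E:mv} says about parabolic induction, which is always unnormalized. Identify the Borel subgroup $B$ of $G$ with the group of matrices $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$. Let $B_0=B\cap K=N_0\rtimes\Gamma$, where $N_0\cong\Z_p$ and $\Gamma\cong\Z_p^\times$, and let $t=\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$. For a representation $Y$ of $B$, let $F$ be the operator on $H^j(B_0,Y)$ given by the action of $t$ followed by corestriction from $tB_0t^{-1}$.

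\begin{lemma}\label{L:borel}
For every $j$ the group $\Ext_G^{3-j}(\Ind_B^GY,k)$ is an extension of the dual of $H^j(B_0,Y)/(F-1)$ by the dual of $H^{j+1}(B_0,Y)^{F=1}$. In particular $\Hom_G(\Ind_B^GY,k)=0$.
\end{lemma}
\begin{proof}
The group $K$ is transitive on $B\backslash G$. The group $I$ has two orbits, with stabilizers conjugate to $B_0$ and $tB_0t^{-1}$, and $\tilde I$ exchanges them. By Shapiro's lemma $H^j(K,\Ind_B^GY)$ and $H^j(\tilde I,\epsilon\otimes\Ind_B^GY)$ are both $H^j(B_0,Y)$, and corestriction becomes $1-F$. Now use \eqref{E:mv}. The last claim holds because $B_0$ has cohomological dimension $2$.
\end{proof}

\section{Representations on the tree}

An edge $e'$ \emph{follows} $e$ if its tail is the head of $e$ and $e'\neq\bar e$. Iterating, we speak of the edges $n$ steps \emph{beyond} $e$. An edge \emph{points away from $e$ at distance $n$} if it is $n\geq 0$ steps beyond $e$ or $\bar e$. Let $\T_e$ be the half of the tree that starts at the head of $e$.

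A coefficient system $W$ attaches a finite dimensional space $W_x$ to each cell $x$ of $\T$, equivariantly under $\tG$, with injections $W_e\to W_v$ for $v$ an end of $e$. Its chain complex $C=[\bigoplus_eW_e\to\bigoplus_vW_v]$ has homology only in degree $0$. Call this homology $\pi$. The same is true over any subtree, and the resulting space embeds in $\pi$. Let $\pi_e\subset\pi$ correspond to $\T_e$. Then
\[
\pi_e\cap\pi_{\bar e}=W_e,\qquad Q_e:=\pi/\pi_{\bar e}=\pi_e/W_e .
\]
We call the following three kinds of representations \emph{standard}. By \cite{BL} and \cite{Br}, an irreducible representation is either standard or the quotient of a principal series by a character.

\begin{enumerate}[(a)]
\item A character $\pi$. Here $W_x=\pi$ for all $x$.

\item A principal series $\pi$, possibly reducible. It is the space of sections of a line bundle on the ends of $\T$. Let $M_e$ be the space of sections supported on the ends of $\T_e$, and $\ell_e\subset M_e$ the line fixed by the pro-$p$ radical of the stabilizer of $e$. Then $W_e=\ell_e\oplus\ell_{\bar e}$, the space $W_v$ is the sum of the $\ell_e$ for $e$ with tail $v$, and $\pi_e=M_e\oplus\ell_{\bar e}$.

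\item A supersingular $\pi$; see \cite[\S10]{BP} and \cite[III.3]{Co}. Here $W_v=\sigma\oplus\tilde\sigma$ is the sum of the two constituents of a principal series of $\GL_2(\F_p)$. They are twists of $\Sym^r$ and $\Sym^{p-1-r}$. The space $W_e$ is the sum of their two highest weight lines, and an element that reverses $e$ exchanges these lines. Conversely, every such system gives a supersingular representation, which is determined by $\{\sigma,\tilde\sigma\}$ and the central character. Two of them are twists over $\bar k$ exactly when their sets $\{r,p-1-r\}$ agree.
\end{enumerate}

In case (c) the system splits as $W^+\oplus W^-$, and so $\pi=\pi^+\oplus\pi^-$. The summands are stable under the subgroup that preserves the parity of vertices. Fix one summand. Its edge spaces are lines $\ell_e$. Its vertex spaces are twists of $\Sym^{r(v)}$, where
\begin{equation}\label{E:r}
r(v)+r(v')=p-1\quad\text{for adjacent } v,v'.
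\end{equation}
The lines $\ell_e$ at $v$ are the $r(v)$-th powers of the points of $\mathbb P^1(\F_p)$. So the Vandermonde determinant gives the following, for any number of such summands:
\begin{equation}\label{E:vdm}
\text{any $\min\bigl(p+1,\,1+\textstyle\sum_ir_i(v)\bigr)$ of the $p+1$ lines $\bigotimes_i\ell_{i,e}$ at $v$ are independent.}
\end{equation}
In case (c) we write $M_e$ for either of the two summands of $\pi_e$.

Thus in cases (b) and (c) there are $d(\pi)$ spaces $M_e$, and $Q_e$ is the sum of the $M_e/\ell_e$. The line $\ell_e$ is contained in the span of the lines $\ell_{e'}$ for $e'$ following $e$. Hence $M_e$ is the increasing union of the spans of the lines $\ell_f$, for $f$ exactly $n$ steps beyond $e$. Put
\[
M_e^{(n)}=\bigoplus_{f\ n\text{ steps beyond }e}M_f .
\]
There are natural surjections $M_e^{(n+1)}\to M_e^{(n)}$ with finite dimensional kernels, and all these spaces are infinite dimensional. In case (c) the kernel of $M_e^{(1)}\to M_e$ has dimension $p-1-r(v)$, where $v$ is the head of $e$. By \eqref{E:r},
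\begin{equation}\label{E:ss}
\text{in case (c), the map $M_e^{(n+2)}\to M_e^{(n)}$ is never injective.}
\end{equation}

Let $U_v$ be the first congruence subgroup of the stabilizer of $v$ in $G$. It lifts to $\mathrm{SL}_2(\Q_p)$, so it acts on every representation of $\tG$. It is uniform, so by \cite{La} the ring $H^*(U_v,k)$ is the exterior algebra on $H^1(U_v,k)=\mathfrak{sl}_2(k)^\vee$.

Let $e$ be an edge with tail $v$. Then $U_v$ permutes the $p$ edges that follow $e$ through a character $\xi_e\in H^1(U_v,\F_p)$. This is the linear form that vanishes on the Borel subalgebra of $e$. The $\xi_e$ lie on a conic, so any three of them are independent. The group $U_v$ also contains a unipotent subgroup $N_e\cong\Z_p$ that is transitive on the edges $n$ steps beyond $e$, for every $n$.

A \emph{ray along $e$} is a representation of $U_v$ with a basis $m_0,m_1,m_2,\ldots$ such that $m_0$ is fixed and, for $j\geq 1$,
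\[
(u-1)m_j\in\xi_e(u)\,m_{j-1}+\langle m_0,\ldots,m_{j-2}\rangle .
\]
Its socle is $km_0$. Its quotients by finite dimensional subrepresentations are again rays along $e$.

\begin{lemma}\label{L:ray}
Each $M_e^{(n)}$, $n\geq0$, is a ray along $e$.
\end{lemma}
\begin{proof}
By transitivity, $M_e^{(n)}$ is an increasing union of cyclic $N_e$-modules. So it has exactly one $N_e$-stable subspace of each finite dimension. These subspaces are stable under $U_v$, because a pro-$p$ group has a stable subspace of each finite dimension. The successive extension classes in $H^1(U_v,k)$ are non-zero, and two consecutive ones have cup product $0$. Hence they are all proportional. For $n=1$ the module is induced from $\ker\xi_e$, so they are proportional to $\xi_e$. The other $n$ follow, since the maps between the $M_e^{(n)}$ have finite dimensional kernels.
\end{proof}

\begin{lemma}\label{L:koszul}
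Let $e_1,\ldots,e_s$ be distinct edges with tail $v$, where $s\leq3$, and let $M_i$ be a ray along $e_i$. The inclusion of the product of the socles induces an isomorphism
\[
H^*(U_v,k)/(\xi_{e_1},\ldots,\xi_{e_s})\cong H^*(U_v,M_1\otimes\cdots\otimes M_s).
\]
In particular $M_1\otimes\cdots\otimes M_s$ is admissible, and for $s=3$ it is isomorphic to $C^\infty(U_v)$.
\end{lemma}
\begin{proof}
Filter the tensor product by the sum of the indices of the basis vectors. The first page of the spectral sequence is $H^*(U_v,k)\otimes M_1\otimes\cdots\otimes M_s$. Up to sign its differential is $\sum_i\xi_{e_i}\otimes\partial_i$, where $\partial_im_j=m_{j-1}$ in $M_i$. Each $\partial_i$ is surjective with kernel the socle, and the $\xi_{e_i}$ are independent. So the second page is $H^*(U_v,k)/(\xi_{e_1},\ldots,\xi_{e_s})$, placed in filtration degree $0$, and the spectral sequence degenerates. If $s=3$, then $H^1$ vanishes and $H^0$ is a line. This characterizes $C^\infty(U_v)$.
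\end{proof}

\section{Euler characteristic}\label{S:median}

Let $\pi_1,\pi_2,\pi_3$ be standard, with chain complexes $C_i$. The complex $C=C_1\otimes C_2\otimes C_3$ is a resolution of $\tau$, indexed by the cells $x=(x_1,x_2,x_3)$ of $\T^3$. View the $x_i$ as vertices of the barycentric subdivision, and let $\mu(x)$ be their median. It is a cell of $\T$. If $x'$ is a face of $x$ of codimension one, then either $\mu(x')=\mu(x)$, or $\mu(x)$ is an edge and $\mu(x')$ is one of its ends. So we have an exact sequence of complexes
\begin{equation}\label{E:median}
0\to\bigoplus_vC_v\to C\to\bigoplus_eC_e\to0,
\end{equation}
where $C_\mu$ is formed by the cells with median $\mu$, and $e$ runs over unoriented edges.

A cell has median $\mu$ exactly when those $x_i$ that differ from $\mu$ lie in different components of $\T-\mu$. Sort these cells by recording, for each $i$, whether $x_i=\mu$ and, if not, which component contains $x_i$. This gives a finite filtration of $C_\mu$, whose graded terms are direct sums of complexes
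\[
Z=Z_1\otimes Z_2\otimes Z_3 .
\]
We call them \emph{pieces}. Each $Z_i$ is either $W_{i,\mu}$, placed in degree $\dim\mu$, or a \emph{branch}, which is the complex formed by the cells of one component. A branch has homology only in degree $0$. If $\mu$ is a vertex, this homology is $Q_{i,e}$ for an edge $e$ with tail $\mu$. If $\mu$ is an edge, it is $\pi_{i,e}$ for an orientation $e$ of $\mu$. The number $s$ of branches is at most $3$ in the first case and at most $2$ in the second.

It follows that $C_v$ has homology only in degree $0$, and that $H_0(C_e)=0$. Put $Y_v=H_0(C_v)$ and $Y_e=H_1(C_e)$. The long exact sequence of \eqref{E:median} shows that $C_e$ has no other homology, and that
\begin{equation}\label{E:res}
0\to\bigoplus_eY_e\to\bigoplus_vY_v\to\tau\to0
\end{equation}
is exact. We write this as $0\to\ind_{\tilde I}^GY_1\to\ind_K^GY_0\to\tau\to0$.

\begin{prop}\label{P:class}
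The representations $Y_0$ and $Y_1$ are admissible, and
\[
[Y_0]=d(\pi_1)d(\pi_2)d(\pi_3)\,[C^\infty(K)],\qquad [Y_1]=0 .
\]
\end{prop}
\begin{proof}
The group $K/U_v=\PGL_2(\F_p)$ acts simply transitively on ordered triples of distinct edges at its vertex $v$. So, by Lemma \ref{L:koszul}, the pieces with $s=3$ contribute $d(\pi_1)d(\pi_2)d(\pi_3)$ copies of $C^\infty(K)$. We show that every other piece has admissible homology, whose induction to $K$ or $\tilde I$ has class $0$. For $s=0$ this is Lemma \ref{L:finite}.

Let $S=U_v\rtimes\F_p^\times$ be the stabilizer of two edges with tail $v$. Let $Y$ be the tensor product of a finite dimensional representation with rays along one or both of these edges, all stable under the preimage of $S$. We claim that $[Y]=0$. It suffices to show $\chi(S,Y)=0$ when the finite dimensional factor is a character. By Lemma \ref{L:koszul}, $H^*(U_v,Y)$ is a twist of the exterior algebra on a quotient of $\mathfrak{sl}_2(k)^\vee$ by root lines. This quotient contains the trivial character of $\F_p^\times$. So the alternating sum of the $H^j(U_v,Y)$ is $0$ as a virtual character of $\F_p^\times$, and the claim follows.

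This settles the pieces with $s=2$ at a vertex. The remaining pieces are stable under the stabilizer of an oriented edge $e$. If $s=1$, then $Q_e$ and $\pi_e$ agree, up to finite dimensional representations, with a sum of modules $M_e^{(1)}$. Each of these is induced from the ray $M_{e'}$ of the stabilizer of $\bar e$ and $e'$, where $e'$ follows $e$. So the claim applies. If $s=2$ and the median is an edge, replace $\pi_{i,e}$ by the modules $M_e$, and $\pi_{j,\bar e}$ by the modules $M_{\bar e}^{(1)}$. The errors are of the kinds already treated. What is left is induced from a product of rays along $e$ and along an edge that follows $\bar e$, so the claim applies again.
\end{proof}

\begin{theorem}\label{T:ep}
Let $\pi_1,\pi_2,\pi_3$ have finite length. The groups $\Ext^i_G(\tau,k)$ are finite dimensional, they vanish for $i>4$, and
\[
\sum_i(-1)^i\dim\Ext^i_G(\tau,k)=-d(\pi_1)\,d(\pi_2)\,d(\pi_3).
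\]
\end{theorem}
\begin{proof}
By long exact sequences we may assume that the $\pi_j$ are standard. By \eqref{E:pd}, $\Ext^i_G(\ind_S^GY,k)$ is dual to $H^{3-i}(S,Y)$. Now apply \eqref{E:res} and Proposition \ref{P:class}.
\end{proof}

\section{Supersingular representations}

In this section and the next all the $\pi_j$ are supersingular. For a complex $Z$ indexed by cells, let $Z^c\subset Z^\vee$ be the complex of cochains with finite support. It is a complex of smooth representations. If $\pi$ has central character $\zeta$, put $\pi'=\pi\otimes(\zeta^{-1}\circ\det)$. Note that $\pi_1'\otimes\pi_2'\otimes\pi_3'\cong\tau$.

\begin{lemma}\label{L:dual}
If $C$ is the chain complex of a supersingular $\pi$, then $C^c$ has cohomology only in degree $1$, equal to $\pi'$.
\end{lemma}
\begin{proof}
Any $p$ of the spaces $W_e$ at $v$ span $W_v$. Applying this at an extreme vertex of the support shows that $H^0=0$. Let $W'_e=W_e^\vee$, twisted by the orientation, and $W'_v=(\bigoplus_{e\ni v}W_e^\vee)/W_v^\vee$. Then $H^1$ is $H_0$ of the system $W'$. For each summand $W^\pm$, the sum $\bigoplus_{e\ni v}W_e^\vee$ is a principal series of $\GL_2(\F_p)$ with constituents $\sigma^\vee$ and $\tilde\sigma^\vee$. So $W'$ is a system of type (c), with $W_v'=\tilde\sigma^\vee\oplus\sigma^\vee$ and central character $\zeta^{-1}$. These are the invariants of $\pi'$.
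\end{proof}

The next lemma says that supersingular representations have no cohomology at infinity.

\begin{lemma}\label{L:germ}
Let $Z$ be a piece, and $S$ an open subgroup of its stabilizer. Then $H^*(S,Z^c)\to H^*(S,Z^\vee)$ is bijective. This remains true if the finite dimensional factors of $Z$ are replaced by arbitrary finite dimensional representations.
\end{lemma}
\begin{proof}
We may assume that $Z$ has a branch, along an edge $e$. Let $v$ be the tail of $e$. Then $U_v$ is a normal open subgroup of the stabilizer of $Z$.

For a branch $Z_i$ and $n\geq1$, let $Z_i^n\subset Z_i$ be the chain complex of the union of the $\T_f$, where $f$ is $n$ steps beyond the edge of that branch. Its homology is the sum of two modules $M^{(n)}$. Replacing each branch by $Z_i/Z_i^n$ gives a finite dimensional quotient $Z^{[n]}$ of $Z$, and $Z^c=\varinjlim\,(Z^{[n]})^\vee$. For a non-empty set $J$ of branches, let $Z_J^n$ be obtained from $Z$ by replacing $Z_i$ with $Z_i^n$ for $i\in J$. The kernel of $Z\to Z^{[n]}$ has a finite resolution by sums of the $Z_J^n$. So it suffices to prove
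\[
\varinjlim_n\Ext^*_S(Z_J^n,k)=0 .
\]

By the Hochschild-Serre spectral sequence we may assume $S\subset U_v$. By Shapiro's lemma we may then assume $S=U_v$, at the cost of one more finite dimensional factor. Filtering the finite dimensional factors by trivial representations, we may drop them. Now replace the branches by their homology.

If the median is an edge and there is a branch along $\bar e$, recall that $M_{\bar e}$ is the quotient of $M_{\bar e}^{(1)}$ by a finite dimensional subspace. Moreover, for $n\geq 1$, $M_{\bar e}^{(n)}$ is the sum of the rays $M_f^{(n-1)}$ over the edges $f\neq e$ with tail $v$.

So in all cases we are reduced to a tensor product of rays along distinct edges with tail $v$, in which at least one factor is of the form $M^{(n)}$. By \eqref{E:ss}, the map $M^{(n+2)}\to M^{(n)}$ kills the socle. By Lemma \ref{L:koszul}, the transition map from $n+2$ to $n$ is then zero on $H^*(U_v,-)$. By \eqref{E:pd} it is zero on $\Ext^*_{U_v}(-,k)$.
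\end{proof}

\begin{prop}\label{P:shift}
For all $i\in\Z$,
\[
\Ext_G^{i+2}(\pi_1\otimes\pi_2\otimes\pi_3,k)\cong\Ext^i_{\tG}(\pi_1,\pi_2'\otimes\pi_3').
\]
For two supersingular representations with inverse central characters,
\[
\Ext_G^{i+1}(\pi_1\otimes\pi_2,k)\cong\Ext^i_{\tG}(\pi_1,\pi_2').
\]
\end{prop}
\begin{proof}
Let $\mathcal J$ be an injective resolution of $k$. Then $\Hom_G(C,\mathcal J)$ computes $\Ext^*_G(\tau,k)$. Consider the subcomplex of maps supported on finitely many $G$-orbits of cells. There are finitely many orbits of pieces. On a piece $Z$ with stabilizer $S$, the inclusion of this subcomplex induces $H^*(S,Z^c)\to H^*(S,Z^\vee)$. So the inclusion is a quasi-isomorphism by Lemma \ref{L:germ}.

The subcomplex is $\Hom_{\tG}(C_1,C_2^c\otimes C_3^c\otimes\mathcal J)$. The terms of $C_1$ are compactly induced from stabilizers of cells, and the terms of $C_2^c\otimes C_3^c\otimes\mathcal J$ are injective over these stabilizers. The first formula now follows from Lemma \ref{L:dual}.

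For the second, which also follows from \cite{Ko} and \cite{SS}, use $C_1\otimes C_2$. Fix the cell $x_1$, cut $C_2$ at $x_1$ into a finite dimensional part and branches, and argue in the same way.
\end{proof}

For an edge $e$ and $n\geq0$, let $\pi^n(e)$ be the intersection of the spaces $\pi_{\bar f}$, over all $f$ that point away from $e$ at distance $n$. These spaces increase with $n$, and their union is $\pi$. Note that
\begin{equation}\label{E:near}
\pi^n(f)\subset\pi_e\quad\text{if $f$ is $n$ steps beyond $e$.}
\end{equation}

\begin{lemma}\label{L:cycle}
Let $\pi_i$, $i\in J$, be either three supersingular representations, or two that are not twists of each other over $\bar k$. Let $X$ be a vector space, and $c$ an alternating function with values in $\bigotimes_i\pi_i\otimes X$. Suppose that
\[
c(f)\in\bigotimes_i\pi_i^n(f)\otimes X
\]
for all edges $f$ within distance $n+1$ of $e$, and that $c$ is closed at every vertex where two such edges meet. Then $c(e)=0$.
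\end{lemma}
\begin{proof}
Let $e'$ be within distance $1$ of $e$. By closedness, $c(e')$ is the sum of the $c(f)$ for $f$ exactly $n$ steps beyond $e'$. By \eqref{E:near} it lies in $\bigotimes\pi_{i,e'}\otimes X$. The same holds for $\bar e'$. Hence $c(e')\in\bigotimes W_{i,e'}\otimes X$.

Now project to one summand $\bigotimes\pi_i^\pm$. By \eqref{E:r}, the values of $\sum_i r_i(v)$ at the two ends of $e$ add up to $|J|(p-1)$. If $|J|=2$, neither of them equals $p-1$. So in both cases $\sum_ir_i(v)\geq p$ at one end $v$. By \eqref{E:vdm} all $p+1$ lines $\bigotimes\ell_{i,e'}$ at $v$ are independent. Closedness at $v$ forces the projection of $c(e)$ to vanish.
\end{proof}

\begin{theorem}\label{T:ss}
If $\pi_1,\pi_2,\pi_3$ are supersingular, then $\Ext^i_G(\tau,k)=0$ for $i\neq3$, and $\Ext^3_G(\tau,k)$ has dimension $8$.
\end{theorem}
\begin{proof}
A $G$-equivariant alternating function with values in $\tau$ satisfies the containment of Lemma \ref{L:cycle} for a single $n$ and all $f$. So if it is closed, it is zero. Thus $\Ext^4$ vanishes. By Proposition \ref{P:shift}, $\Ext^0$ and $\Ext^1$ vanish, and $\Ext^2$ is the space of $\tG$-maps $\phi:\pi_1\to\pi_2'\otimes\pi_3'$.

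Let $\phi$ be such a map. By equivariance there is $n$ with $\phi(W_{1,f})\subset\pi_2'^{\,n}(f)\otimes\pi_3'^{\,n}(f)$ for all $f$. The space $W_{1,e}$ lies in the sum of the $W_{1,f}$, for $f$ exactly $n$ steps beyond $e$, and likewise for $\bar e$. By \eqref{E:near},
\[
\phi(W_{1,e})\subset W'_{2,e}\otimes W'_{3,e}.
\]
Consider a component $\pi_1^\pm\to\pi_2'^\pm\otimes\pi_3'^\pm$ of $\phi$. By \eqref{E:r}, we have $r_2'(v)+r_3'(v)>r_1(v)$ at one end $v$ of $e$. Choose $r_1(v)+2$ edges at $v$, one of which is $e$. By \eqref{E:vdm}, the corresponding lines in $\pi_1^\pm$ satisfy a linear relation in which every line occurs, while the corresponding lines in the target are independent. So the component kills $\ell_{1,e}$. As these lines span $\pi_1^\pm$, we get $\phi=0$.

The dimension of $\Ext^3$ is now given by Theorem \ref{T:ep}.
\end{proof}

\section{Restricting to the diagonal}

Assume in this section that no two of the $\pi_j$ are twists of each other over $\bar k$. (Because of the condition on central characters, this forces $p\geq7$.)

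We first describe the space $Y_e$ of \eqref{E:res}. Orient $e$, let $v$ be its tail, and consider the composite $Y_e\to Y_v\to\tau$. It changes sign if $e$ is reversed. We claim that it identifies $Y_e$ with
\begin{equation}\label{E:hexagon}
\sum_{\{i,j,l\}=\{1,2,3\}}W_{i,e}\otimes\pi_{j,e}\otimes\pi_{l,\bar e}\ \subset\ \tau .
\end{equation}
Indeed, replace the branches in $C_e$ by their homology. This gives a quasi-isomorphic complex with $1$, $6$ and $6$ terms in degrees $3$, $2$ and $1$. The terms in degree $1$ are those in \eqref{E:hexagon}, and all maps, including the map to $\tau$, are inclusions up to sign.

Choose complements to $W_{i,e}$ in $\pi_{i,e}$ and in $\pi_{i,\bar e}$. Then \eqref{E:hexagon} and the complex both split into summands, which involve two, one or none of the complements. Such a summand occurs in degrees $3,2,1$ with multiplicities $(0,0,1)$, $(0,1,2)$ and $(1,6,6)$, respectively. As $C_e$ has homology only in degree $1$, each summand occurs exactly once in $Y_e$. This proves the claim.

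\begin{lemma}\label{L:local}
There is a constant $N$ with the following property. Let $c$ be an alternating function with $c(e)\in Y_e\subset\tau$ for all $e$, which is closed at all vertices within distance $N$ of $e_0$. Then $c(e_0)=0$.
\end{lemma}
\begin{proof}
Each of the three steps below uses closedness only within a bounded distance of the edge $e$ under consideration. Let $q_{i,f}:\pi_i\to Q_{i,f}$ be the projection.

Let $f$ and $g$ point away from $e$, and let $\{i,j,l\}=\{1,2,3\}$. By \eqref{E:hexagon}, the map $q_{j,f}\otimes q_{l,g}$ kills $Y_e$ if $f$ and $g$ are on the same side of $e$. If they are on opposite sides, it sends $Y_e$ into $W_{i,e}\otimes Q_{j,f}\otimes Q_{l,g}$.

Suppose that they are on opposite sides, at distance at least $1$. Let $e_-,e,e_+$ be consecutive edges of the path that joins them, and put $c'=(q_{j,f}\otimes q_{l,g})c$. Then $c'$ vanishes on all other edges at the two ends of $e$. By closedness $c'(e_-)=c'(e)=c'(e_+)$. But $W_{i,e_-}\cap W_{i,e}\cap W_{i,e_+}=0$, since for each summand $r_i(v)\geq1$ at one end $v$ of $e$. Hence
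\[
(q_{j,f}\otimes q_{l,g})\,c(e)=0\quad\text{whenever $f$ and $g$ point away from $e$ at distance $\geq1$.}
\]

Next fix $g$ and put $c''=q_{3,g}\,c$. If $g$ points away from an edge $h$ at distance at least $1$, the first step gives $c''(h)\in\pi_1^1(h)\otimes\pi_2^1(h)\otimes Q_{3,g}$. Apply Lemma \ref{L:cycle} to the pair $\pi_1,\pi_2$, with $n=1$. It gives $c''(e)=0$ whenever $g$ points away from $e$ at distance $3$. By symmetry in the three factors, $c(e)\in\bigotimes_i\pi_i^3(e)$.

Finally, Lemma \ref{L:cycle} for the three factors, with $n=3$, gives $c(e_0)=0$.
\end{proof}

\begin{prop}\label{P:inj}
The representation $\tau$ is locally injective.
\end{prop}
\begin{proof}
Let $\mathcal K=\bigoplus_\mu C_\mu^\vee$ be the complex of those cochains on $\T^3$ whose support has finitely many medians. It contains $C^c$. Let $S$ be a compact open subgroup of $G$. The quotient $\mathcal K/C^c$ has a finite filtration whose graded terms are direct sums of complexes $Z^\vee/Z^c$, permuted by $S$. By Lemma \ref{L:germ} and Shapiro's lemma, $H^*(S,C^c)=H^*(S,\mathcal K)$. By Lemma \ref{L:dual}, $C^c$ has cohomology only in degree $3$, equal to $\tau$. Thus
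\[
H^j(S,\tau)\cong H^{j+3}(S,\mathcal K).
\]

By \eqref{E:median}, $\mathcal K$ has cohomology only in degrees $0$ and $1$, and $H^1(\mathcal K)$ is the cokernel of $\bigoplus_vY_v^\vee\to\bigoplus_eY_e^\vee$. Consider the boundary map $\partial:\bigoplus Y_e\to\bigoplus Y_v$, where $v$ runs over the vertices within distance $N$ of $e_0$, and $e$ over the edges at these vertices. By Lemma \ref{L:local}, the projection to $Y_{e_0}$ vanishes on the kernel of $\partial$. So every linear form on $Y_{e_0}$ factors through $\partial$, which means that it is a coboundary. Hence $H^1(\mathcal K)=0$.

So $\mathcal K$ has cohomology only in degree $0$, and $H^{j+3}(S,\mathcal K)=0$ for $j>0$. Therefore $H^1(S,\tau)=0$ for all $S$. This means that $\tau$ is injective over every open pro-$p$ subgroup, and so over every compact open subgroup.
\end{proof}

\begin{lemma}\label{L:split}
If $X$ is locally injective, then $\Ext^1_G(\tau,X)=0$.
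\end{lemma}
\begin{proof}
Let $G^+$ be the subgroup of index $2$ that preserves the parity of vertices. It suffices to prove the vanishing over $G^+$, for one summand $\bigotimes\pi_i^\pm$, which we again call $\tau$. Let $e$ be an edge with stabilizer $I$, and let $K_v$, $K_{v'}$ be the stabilizers of its tail and head. By the analogue of \eqref{E:mv} for $G^+$, we must write each $\phi\in\Hom_I(\tau,X)$ as the sum of a $K_v$-map and a $K_{v'}$-map.

Put $\tau_e=\bigotimes\pi_{i,e}^\pm$. Then $\tau_e\cap\tau_{\bar e}$ is the line $L=\bigotimes\ell_{i,e}$. As in the proof of Lemma \ref{L:cycle}, at one end of $e$, say $v$, the $p+1$ translates of $L$ are independent. So $\ind_I^{K_v}L$ embeds in $\tau$. Since $X$ is injective over $K_v$, the map $\phi|_L$ extends to a $K_v$-map on $\tau$. Subtracting it, we may assume $\phi(L)=0$.

Now the map equal to $\phi$ on $\tau_e$ and to $0$ on $\tau_{\bar e}$ is well defined, and it extends to an $I$-map on $\tau$. So $\phi$ is the sum of a map that kills $\tau_{\bar e}$ and a map that kills $\tau_e$. By symmetry, assume that $\phi$ kills $\tau_{\bar e}$.

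For $f=ge$ with $g\in G^+$, put $\phi_f=g\phi g^{-1}$. It kills $\tau_{\bar f}$. For a vertex $w$, let $\Phi_w$ be the sum of the $\phi_f$ over those $f\in G^+e$ that point away from $w$. A given vector lies in $\tau_{\bar f}$ for all but finitely many of these $f$, so the sum is well defined. It commutes with $K_w$, and $\Phi_v-\Phi_{v'}=\phi$.
\end{proof}

\begin{theorem}\label{T:free}
Let $\pi_1,\pi_2,\pi_3$ be supersingular, with no two of them twists of each other over $\bar k$. Then for some $m$
\[
\pi_1\otimes\pi_2\otimes\pi_3\ \oplus\ C_c^\infty(G)^m\ \cong\ C_c^\infty(G)^{m+8}.
\]
\end{theorem}
\begin{proof}
Choose resolutions $\mathcal J_0$ and $\mathcal J_1$ of $Y_0$ and $Y_1$, of length $3$, by admissible injective representations. The terms of $\ind_K^G\mathcal J_0$ are injective over $\tilde I$, so the first map of \eqref{E:res} lifts to a map $\ind_{\tilde I}^G\mathcal J_1\to\ind_K^G\mathcal J_0$. Its cone $P^\bullet$ is a complex in $\mathcal P$, in degrees $-1,\ldots,3$, whose only cohomology is $\tau$ in degree $0$.

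Let $X^j$ be the kernel of $P^j\to P^{j+1}$. Then $X^0$ is an extension of $\tau$ by $P^{-1}$. By Lemma \ref{L:split} it is $\tau\oplus P^{-1}$, and by Proposition \ref{P:inj} it is locally injective. From the exact sequences $0\to X^j\to P^j\to X^{j+1}\to0$ we see in turn that $X^1$ and $X^2$ are locally injective. Starting from $X^3=P^3$ and using \eqref{E:proj}, we see in turn that these sequences split for $j=2,1,0$, and that $X^j\in\mathcal P$. Hence
\[
\tau\oplus P^{\mathrm{odd}}\cong P^{\mathrm{even}} .
\]
On the other hand, Proposition \ref{P:class} says that $\mathcal J_0^{\mathrm{even}}\cong\mathcal J_0^{\mathrm{odd}}\oplus C^\infty(K)^8$ and $\mathcal J_1^{\mathrm{even}}\cong\mathcal J_1^{\mathrm{odd}}$. So $P^{\mathrm{even}}\cong P^{\mathrm{odd}}\oplus\CC^8$. Add to both sides a complement of $P^{\mathrm{odd}}$ in some $\CC^m$.
\end{proof}

\smallskip
\noindent
{\bf Remark:} Let $I_1$ be the pro-$p$ radical of $I$. By a theorem of Ollivier \cite{Ol}, $\CC^{I_1}$ is a projective module over the Hecke algebra of $I_1$. So the pro-$p$ Iwahori component of $\tau$ is projective, as the Iwahori component is in \cite{CS}.

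\section{Blocks}

We use the following facts from \cite{Pa2}, where characters of $\Q_p^\times$ are viewed as Galois characters, with $\omega(x)=x|x|$ mod $p$. Blocks with central character $\zeta$ correspond to semisimple two-dimensional $\bar\rho$ with $\det\bar\rho=\zeta\omega$. If $\bar\rho$ is irreducible, the block consists of the supersingular $\pi$ with $\V(\pi)=\bar\rho$. If $\bar\rho=\alpha\oplus\beta$, it consists of the constituents of $\Ind(\alpha\otimes\beta\omega^{-1})$ and $\Ind(\beta\otimes\alpha\omega^{-1})$, and $\V$ takes the first of these to $\beta$. In particular, the character $\alpha\circ\det$ belongs to $\alpha\oplus\alpha\omega$. The functor $\V$ commutes with twists. All Ext groups between representations of finite length in different blocks vanish.

Fix three blocks whose central characters multiply to $1$, and put
\[
\bar V=\bar\rho_1\otimes\bar\rho_2\otimes\bar\rho_3\otimes\omega^{-1}.
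\]
Its image has order prime to $p$, so it is semisimple, and $\bar V^\vee\otimes\omega\cong\bar V$. By Tate duality, if $H^0(\Q_p,\bar V)=0$ then also $H^2(\Q_p,\bar V)=0$.

\begin{lemma}\label{L:ps}
Assume $H^0(\Q_p,\bar V)=0$. Let $\pi_1,\pi_2,\pi_3$ be standard representations in the three blocks, with $\pi_3=\Ind(\alpha_3\otimes\beta_3\omega^{-1})$. Then $\Ext^i_G(\tau,k)=0$ for $i\neq3$.
\end{lemma}
\begin{proof}
We have $\tau=\Ind_B^G(\pi_1\otimes\pi_2\otimes\alpha_3)$, and we apply Lemma \ref{L:borel}.

Let $e$ be the edge whose head is fixed by $K$ and which points away from the end fixed by $B$. If $\pi_j$ is not a character, let $M_j$ be the sum of its $d(\pi_j)$ rays $M_e$. It is stable under $B_0$ and $t$, and $\Omega_j=\bigcup_nt^{-n}M_j$ is a representation of $B$. If $\pi_j$ is supersingular then $\Omega_j=\pi_j$. If $\pi_j=\Ind(\alpha_j\otimes\beta_j\omega^{-1})$ then $\pi_j/\Omega_j=\alpha_j$. So it suffices to treat $Y=Y_1\otimes Y_2\otimes\alpha_3$, where each $Y_j$ is $\Omega_j$ or a character $\alpha_j$ occurring in $\bar\rho_j$. We may replace $\Omega_j$ by $M_j$, since $F$ is locally nilpotent on the cohomology of the quotient.

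If $Y=\alpha_1\alpha_2\alpha_3$, then $F=0$ on $H^0(N_0,Y)$. On $H^1(N_0,Y)$ the operator $F$ and the group $\Gamma$ act through the character $\alpha_1\alpha_2\alpha_3\omega^{-1}$ of $\Q_p^\times$. It occurs in $\bar V$, so it is non-trivial. Hence $F-1$ is bijective on $H^*(B_0,Y)$.

If $Y=M_1\otimes\alpha_2\alpha_3$, then $Y$ is injective over $N_0$, and its invariants are spanned by the lines $\ell_e$. For a principal series, $F$ and $\Gamma$ act on this line through $\beta_1\alpha_2\alpha_3\omega^{-1}$, which is again non-trivial. For a supersingular representation, $F$ maps each of the two lines into the other. The sum over $N_0/N_0^p$ vanishes on $\Sym^r$ for $r<p-1$, so $F$ kills one of the lines. In both cases $F-1$ is bijective on $H^*(B_0,Y)$. The case $\alpha_1\otimes M_2\otimes\alpha_3$ is the same.

Finally let $Y=M_1\otimes M_2\otimes\alpha_3$. It is injective over $N_0$. The dual $M_j^\vee$ is free over $k[[N_0]]=k[[T]]$. By the definition of $\V$ in \cite[IV]{Co}, $M_j^\vee[1/T]$ is the $(\varphi,\Gamma)$-module of $\V(\pi_j)^\vee\otimes\omega$, and the operator $\psi$ is the transpose of $t$. After applying $-1\in\Gamma$ in the second factor, the dual of $Y^{N_0}$ becomes
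\[
L=M_1^\vee\otimes_{k[[T]]}M_2^\vee\otimes\alpha_3^{-1}.
\]
This is a lattice in the $(\varphi,\Gamma)$-module $D$ of $V'=\V(\pi_1)^\vee\otimes\V(\pi_2)^\vee\otimes\alpha_3^{-1}\omega^2$. The transpose of $F$ is $x\otimes y\mapsto\sum_{u\in N_0/N_0^p}\psi(u^{-1}x)\otimes\psi(uy)$, which is the operator $\psi$ of $D$. Note that $V'$ is a direct summand of $\bar V^\vee\otimes\omega\cong\bar V$.

Let $\gamma$ be a topological generator of $\Gamma$, and let $h^*$ denote the cohomology of the Koszul complex of $\psi-1$ and $\gamma-1$. By Lemma \ref{L:borel}, the groups $\Ext^i_G(\Ind_B^GY,k)$ vanish for $i\leq1$, and are $h^0(L)$ and $h^2(L)$ for $i=2$ and $i=4$. By \cite{He} and \cite{CC}, $h^*(D)=H^*(\Q_p,V')$, so $h^0(D)=h^2(D)=0$.

It remains to see that $h^*(D/L)=0$. Since $\psi(T^{-pn}L)\subset T^{-n}L$, the operator $\psi$ is locally nilpotent on $D/T^{-1}L$. So $h^*(D/L)=h^*(T^{-1}L/L)$. Its degree $2$ part is a quotient of $h^2(D)$, hence zero. As $T^{-1}L/L$ is finite dimensional, $(1,1)$ is then not a joint eigenvalue of $(\psi,\gamma)$ on it, and all its cohomology vanishes.
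\end{proof}

\begin{theorem}\label{T:blocks}
The following are equivalent.
\begin{enumerate}[(1)]
\item $H^0(\Q_p,\bar V)=0$.
\item $\Ext^i_G(\tau,k)=0$ for all $i\neq3$ and all $\pi_1,\pi_2,\pi_3$ of finite length in the three blocks.
\end{enumerate}
When they hold, $\Ext^3_G(\tau,k)$ has dimension $d(\pi_1)d(\pi_2)d(\pi_3)$. They always hold if the three blocks are supersingular.
\end{theorem}
\begin{proof}
Assume (1), and first let the $\pi_j$ be standard. If one is a principal series, apply Lemma \ref{L:ps}. If all are supersingular, apply Theorem \ref{T:ss}. Otherwise we may assume that $\pi_3=\alpha\circ\det$, so that $\bar\rho_3=\alpha\oplus\alpha\omega$, and there are two cases.

If $\pi_2=\eta\circ\det$, our groups are $\Ext^i_{\tG}(\pi_1,(\eta\alpha)^{-1}\circ\det)$. They vanish unless $\bar\rho_1=(\eta\alpha)^{-1}\otimes(1\oplus\omega)$. If $\pi_1$ and $\pi_2$ are supersingular, Proposition \ref{P:shift} gives
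\begin{equation}\label{E:char}
\Ext^{i+1}_G(\tau,k)\cong\Ext^i_{\tG}(\pi_1\otimes(\alpha\circ\det),\pi_2').
\end{equation}
These groups vanish unless $\bar\rho_1\otimes\alpha\cong\bar\rho_2^\vee\otimes\omega$. Both exceptions contradict (1).

So (2) holds for standard representations. If one of them is a character, Theorem \ref{T:ep} shows that $\Ext^3$ vanishes too. By long exact sequences all Ext groups then vanish whenever one factor is a character. So a twist of the Steinberg representation can be replaced by the principal series of which it is a quotient. This gives (2) for irreducible representations, and then for all of finite length. The dimension is given by Theorem \ref{T:ep}.

Now assume that $\bar V$ contains the trivial character. If all $\bar\rho_j$ are irreducible, then $\bar V$ is a sum of four representations induced from characters $\theta$ of the unramified quadratic extension. The product of $\theta$ with its conjugate is $\omega$, so $\theta\neq1$. Hence this case does not occur. If exactly one $\bar\rho_j$ is irreducible, then $\bar V$ has no one-dimensional constituent, so this case does not occur either.

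If only $\bar\rho_1$ and $\bar\rho_2$ are irreducible, then $\bar\rho_1\otimes\alpha\cong\bar\rho_2^\vee\otimes\omega$ for some $\alpha$ in $\bar\rho_3$. Comparing determinants gives $\bar\rho_3=\alpha\oplus\alpha\omega$. For $\pi_3=\alpha\circ\det$, formula \eqref{E:char} gives $\Ext^1_G(\tau,k)\neq0$.

If all three are reducible, write $\bar\rho_j=\alpha_j\oplus\beta_j$ with $\alpha_1\alpha_2\alpha_3=\omega$, and take $\pi_j=\Ind(\alpha_j\otimes\beta_j\omega^{-1})$. Then $\tau$ has the quotient $\Ind_B^G\omega$, and the kernel is also induced from $B$. By the last claim of Lemma \ref{L:borel}, $\Ext^1_G(\Ind_B^G\omega,k)$ embeds in $\Ext^1_G(\tau,k)$. It is non-zero by the same lemma, because $H^2(B_0,\omega)$ is a line on which $F=1$. So (2) fails.
\end{proof}

\section{Families}\label{S:families}

Let $E$ be a finite extension of $\Q_p$, with ring of integers $O$, uniformizer $\varpi$ and residue field $k$. Now $Y^\vee$ denotes the Pontryagin dual. For a smooth torsion $O[G]$-module $X$, put $\mathcal E^i(X)=\Ext^i_{O[G]}(X,E/O)$. Injective objects are divisible. So if $\varpi^nX=0$, this is the Ext group from $X$ to $O/\varpi^n$ over $(O/\varpi^n)[G]$. Formulas \eqref{E:pd} and \eqref{E:mv} hold with $E/O$ in place of $k$.

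Let $R$ be a complete noetherian local $O$-algebra, with maximal ideal $\mathfrak m$ and residue field $k$. Let $P$ be a topologically free compact $R$-module with a continuous $R$-linear action of $G$, such that $P/\mathfrak mP=\tau^\vee$. For a finitely generated $R$-module $\mathsf M$, put
\[
\mathcal S^i(\mathsf M)=\mathcal E^i\bigl((\mathsf M\otimes_RP)^\vee\bigr).
\]
By Theorem \ref{T:ep} these groups are finite if $\mathsf M$ has finite length. Hence in general $\mathcal S^i(\mathsf M)=\varprojlim\mathcal S^i(\mathsf M/\mathfrak m^n\mathsf M)$.

\begin{prop}\label{P:family}
Assume that the $\pi_j$ lie in blocks with $H^0(\Q_p,\bar V)=0$. Then $\mathcal S^i=0$ for $i\neq3$. The module $\mathcal S=\mathcal S^3(R)$ is free of rank $d(\pi_1)d(\pi_2)d(\pi_3)$, and $\mathcal S^3(\mathsf M)=\mathcal S\otimes_R\mathsf M$.
\end{prop}
\begin{proof}
For $\mathsf M$ of finite length the vanishing follows from Theorem \ref{T:blocks}, by induction on the length. So $\mathcal S^3$ is an exact $R$-linear functor on finite $R/\mathfrak m^n$-modules. Such a functor is the tensor product with its value on $R/\mathfrak m^n$, and that value is flat, hence free. The rank is read off at $\mathsf M=k$. Now pass to the limit.
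\end{proof}

Let $\Pi_1,\Pi_2,\Pi_3$ be absolutely irreducible admissible unitary Banach representations of $\tG$ whose central characters multiply to $1$. Assume that they are non-ordinary, that is, attached to two-dimensional irreducible Galois representations. By \cite{Pa2}, the reduction $\pi_j$ of the unit ball of $\Pi_j$ has finite length, lies in one block, and has $d(\pi_j)=2$. Let $\Theta$ be the unit ball of $\Pi=\Pi_1\wot\Pi_2\wot\Pi_3$. As in \cite{CW}, put
\[
\Ext^i_G(\Pi,E)=\bigl(\varprojlim_n\mathcal E^i(\Theta/\varpi^n)\bigr)[1/p].
\]
Let $C_0(G)$ be the space of continuous $E$-valued functions on $G$ that vanish at infinity.

\begin{cor}\label{C:banach}
The spaces $\Ext^i_G(\Pi,E)$ are finite dimensional, with Euler characteristic $-8$. If $H^0(\Q_p,\bar V)=0$, they vanish for $i\neq3$. If the $\pi_j$ are as in Theorem \ref{T:free}, then
\[
\Pi_1\wot\Pi_2\wot\Pi_3\ \oplus\ C_0(G)^m\ \cong\ C_0(G)^{m+8}.
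\]
\end{cor}
\begin{proof}
Take $R=O$ and $P=\Hom_O(\Theta,O)$. The long exact sequence for multiplication by $\varpi$, Nakayama's lemma and Theorem \ref{T:ep} give the first claim. Proposition \ref{P:family} gives the second.

For the third, let $\CC_n=C_c^\infty(G,O/\varpi^n)$ and $X_n=\Theta/\varpi^n\oplus\CC_n^m$. Theorem \ref{T:free} gives an isomorphism $\CC_1^{m+8}\to X_1$. Suppose that it has been lifted to $\CC_n^{m+8}\to X_n$. Pull back the extension $0\to X_1\to X_{n+1}\to X_n\to0$ to $\CC_{n+1}^{m+8}$. As $\CC_{n+1}$ is flat over $O/\varpi^{n+1}$, the resulting extension is the pullback of its reduction modulo $\varpi$. This reduction splits by \eqref{E:proj}. So the map lifts again. Each lift is an isomorphism by flatness, and we pass to the limit.
\end{proof}

We end with the global application. Let $\mathbb D$ be a definite quaternion algebra over $\Q$, split at $p$, and let $K^p$ be a compact open level away from $p$. Put
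\[
\mathcal Y=\mathbb D^\times\backslash(\mathbb D\otimes\mathbb A_f)^\times/K^p,\qquad\bar{\mathcal Y}=\mathcal Y/\mathbb A_f^\times .
\]
Fix three continuous $O^\times$-valued characters of $\mathbb A_f^\times/\Q^\times$ with product $1$, and three supersingular blocks with the corresponding central characters. The continuous $O$-valued functions on $\mathcal Y$ with the $j$-th central character form the unit ball of an admissible Banach representation. Let $\mathcal A_j$ be its summand in the $j$-th block.

Let $R_j$ be the deformation ring of $\bar\rho_j$ with fixed determinant. By \cite{Pa2}, there is a topologically free $R_j$-module $P_j$ with an action of $\tG$, lifting $\pi_j^\vee$. Moreover $\mathsf M\mapsto\mathsf M\wot_{R_j}P_j$ is an equivalence between compact $R_j$-modules and duals of locally finite representations in the block. So
\[
\Hom_O(\mathcal A_j,O)=\mathsf M_j\otimes_{R_j}P_j
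\]
for an $R_j$-module $\mathsf M_j$, which is finitely generated by admissibility. Let $R$, $P$ and $\mathsf M$ be the completed tensor products over $O$ of the $R_j$, $P_j$ and $\mathsf M_j$. By Proposition \ref{P:family}, $\mathcal S$ is a free $R$-module of rank $8$.

A point $x_j:R_j\to O$ gives the unit ball $\Theta_{x_j}$ of a Banach representation. An $x_j$-linear map $\lambda_j:\mathsf M_j\to O$ is the same thing as a $\tG$-map $\Theta_{x_j}\to\mathcal A_j$. Given three such maps, write $x$ and $\lambda$ for their tensor products. Multiplication of functions gives a $G$-map
\[
\iota_\lambda:\Theta_x=\Theta_{x_1}\wot\Theta_{x_2}\wot\Theta_{x_3}\to C(\bar{\mathcal Y},O).
\]
Restriction to $K$ and \eqref{E:pd} give a map from $\mathcal S\otimes_xO=\mathcal E^3(\Theta_x\otimes E/O)$ to $H^0(K,\Theta_x\otimes E/O)^\vee$. So we get a pairing $\langle s,\phi\rangle\in O$, for $s\in\mathcal S\otimes_xO$ and $\phi\in\Theta_x^K$. Both $\mathcal S$ and this pairing are purely local. For $y\in\bar{\mathcal Y}$ let $K_y$ be its stabilizer in $K$, a finite group of order prime to $p$.

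\begin{theorem}\label{T:L}
There is an element $\mathcal L\in\mathcal S\otimes_R\mathsf M\cong\mathsf M^8$ such that, for all $x$ and $\lambda$ as above and all $\phi\in\Theta_x^K$,
\[
\langle\lambda(\mathcal L),\phi\rangle=\sum_{y\in\bar{\mathcal Y}/K}\frac{\iota_\lambda(\phi)(y)}{|K_y|}.
\]
\end{theorem}
\begin{proof}
Let $X=C^\infty(\bar{\mathcal Y},E/O)$. The weighted sum over $\bar{\mathcal Y}/K$ is an element of $H^0(K,X)^\vee=\Ext^3_K(X,E/O)$. Composed with corestriction from $I$, it becomes the weighted sum over $\bar{\mathcal Y}/I$. The latter is invariant under $\tilde I$, so it kills $H^0(\tilde I,X\otimes\epsilon)$. By \eqref{E:mv} the weighted sum therefore comes from a class in $\mathcal E^3(X)$.

Pull this class back along the multiplication map $\mathcal A_1\wot\mathcal A_2\wot\mathcal A_3\otimes E/O\to X$. The source is the dual of $\mathsf M\otimes_RP$, so we obtain $\mathcal L\in\mathcal S^3(\mathsf M)$. By Proposition \ref{P:family} this group is $\mathcal S\otimes_R\mathsf M$. By functoriality $\lambda(\mathcal L)$ is the pullback of the class along $\iota_\lambda$, which is the formula.
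\end{proof}

\smallskip
\noindent
{\bf Remark:} Suppose that the $\lambda_j$ come from classical eigenforms of balanced weights, and take $\phi$ locally algebraic. The right side is then the classical trilinear period, whose square is related to the central value of the triple product $L$-function by \cite{HK} and \cite{Ic}. The forms may be supercuspidal at $p$. Top degree classes in completed cohomology have been used to construct $p$-adic $L$-functions before; see \cite{LS}. What Theorem \ref{T:ss} adds is that eight coordinates suffice, over the whole deformation space.

\end{document}
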